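\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}

\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Curves of low genus on a very general hypersurface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{{\it Mathematics Subject Classification}: 14J70, 14H50, 14N25, 32Q45.
{\it Key words}: projective hypersurfaces, geometric genus, algebraic hyperbolicity, gaps.}

\begin{document}

\begin{abstract}
Let $X\subset\PP^r$, $r\ge3$, be a very general hypersurface of large degree $d$. We prove that an irreducible curve on $X$ of degree $e\le\epsilon d^3$ and geometric genus $g$ satisfies
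$$2g-2\ge(d-1)e-2d-\kappa\,e/d,$$
where $\epsilon,\kappa>0$ depend only on $r$. This exceeds the canonical degree $(d-r-1)e$, and it is optimal up to the value of $\kappa$. The curves whose genus is close to the bound are cut out on $X$ by surfaces. Conversely, we bound, independently of $d$, the amount by which the genus of the intersection of $X$ with a surface can fall short of its expected value. As an application, we show that the integers which are not genera of curves on a very general surface in $\PP^3$ form at least $cd^{5/4}$ separated intervals, with $c>0$, and that $d^{5/4}$ is the exact order of the number of those with at least $d/2$ elements.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

How small can the geometric genus $g$ of an irreducible curve $C$ of degree $e$ be, if $C$ lies on a very general hypersurface $X$ of degree $d$ in $\PP^r$?

Clemens \cite{Cl} and Ein \cite{Ein} proved that $2g-2\ge(d-2r+1)e$. For $r=3$ the inequality is strict by Xu \cite{Xu} and Chiantini--Lopez \cite{CL}, and Coskun--Riedl \cite{CR} improved it to $2g-2\ge(d-5+\frac1d)e$. Refinements of the method (see, e.g., \cite{CRan,LZ,Seo,Vo2}) have by now decided which very general hypersurfaces are algebraically hyperbolic. These arguments limit the negativity of the normal sheaf of $C$ in $X$, and the resulting bounds are at most the canonical degree $K_X\cdot C=(d-r-1)e$.

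The obvious curves on $X$ have larger genus than this. If $\Sigma\subset\PP^r$ is a surface of degree $n$ whose general hyperplane section has geometric genus $\pi$, and $X$ is general with respect to $\Sigma$, then $X\cap\Sigma$ has degree $nd$ and geometric genus
\begin{equation}\label{eq:gamma}
\gamma(n,\pi):=\frac{nd(d-1)}2+d(\pi-1)+1.
\end{equation}
Our main result is that, in a wide range of degrees, no curve does essentially better than the ones with $\pi=0$. Namely, there are $\epsilon,\kappa>0$, depending only on $r$, such that for $d$ large
\begin{equation}\label{eq:main}
2g-2\ \ge\ (d-1)e-2d-\kappa\,\frac ed
\end{equation}
for all curves with $e\le\epsilon d^3$ (see Theorem \ref{thm:main}). The first two terms do not depend on $r$. They are sharp, and so is the order of the third one (see Example \ref{ex:cone}).

The proof has two parts. In \S\ref{sec:surf} we allow the surface $\Sigma$ to depend on $X$ and to have arbitrary singularities. We prove that if $(n+\pi)^2/n$ is small compared with $d^2$, then $X$ pulls back to a reduced, irreducible curve on the normalization of $\Sigma$. Its genus differs from $\gamma(n,\pi)$ by at most a constant times $(n+\pi)^2/n$ (see Theorem \ref{thm:surf}). The idea of working on a desingularization of $\Sigma$ comes from Ciliberto--Flamini--Zaidenberg \cite[\S4]{CFZ}, who go through the classification of cubics and quartics in $\PP^3$. We replace classification by the construction of a nef divisor, based on the logarithmic genus bound of Chen and Pacienza--Rousseau.

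In \S\ref{sec:curves} we produce the surface. A curve with $e\le\epsilon d^3$ and $2g-2\le(d+1)e$ has a very unstable normal bundle in $\PP^r$. Its deformations along the destabilizing direction sweep out a surface $\Sigma$ with $\pi\le5n$, and $C=X\cap\Sigma$ (see Theorems \ref{thm:str} and \ref{thm:ci}). Griffiths and Harris \cite{GH} asked whether, for $r=4$, every curve on $X$ is cut out by a surface. Voisin \cite{Vo1} showed that this is false, whereas Chen and Yang \cite{CY} proved it for $e\le sd$, with $s$ fixed and $d$ large. Like them, we play Castelnuovo's bound against the one of Clemens and Ein. The link between complete intersections and the splitting of the normal bundle sequence is classical, see \cite{EGPS}.

In \S\ref{sec:gaps} we take $r=3$ and consider the set ${\rm Gaps}(d)$ of non-negative integers which are not genera of curves on $X$. It was shown in \cite{CFZ} that this set is finite, its first two maximal intervals were computed, and it was asked how many such intervals there are (see also \cite{CFZ2}). Looking only at nodal curves with the expected number of parameters, as in \cite{CC}, one would guess $O(d^{2/3})$ of them; cf.\ \cite[Remarks 2.5 and 3.1]{CFZ}. We prove that the number of intervals with at least $d/2$ elements has order exactly $d^{5/4}$ (see Theorem \ref{thm:gaps}).

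Some problems remain open. We do not know whether \eqref{eq:main} holds for curves of all degrees, nor what the best value of $\kappa$ is. For the total number of gap intervals, short ones included, we only obtain a lower bound.

\subsection*{Notation and conventions}
The ground field is $\mathbb C$. We fix $r\ge3$. All constants depend only on $r$, and $a\lesssim b$ means that $a\le cb$ for some constant $c>0$. Throughout, \emph{$d$ is large in terms of $r$}. We let $R_k$ be the space of forms of degree $k$ on $\PP^r$, and $X=\{F=0\}$ a very general hypersurface of degree $d$.

Curves and surfaces are reduced and irreducible unless otherwise stated, and genus means geometric genus. For a subvariety $W\subset\PP^r$ we write $I_W(k)\subset R_k$ for the forms vanishing on $W$, and $h_W(k)=\dim R_k/I_W(k)$. The \emph{sectional genus} $\pi$ of a surface $\Sigma\subset\PP^r$ of degree $n$ is the geometric genus of its general hyperplane section, and we set
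$$\tau=\tau(\Sigma):=1+\pi/n .$$
Thus $\tau\ge1$ and $\tau^2n=(n+\pi)^2/n$. The pull-back of the hyperplane class to any model of $\Sigma$ is denoted by $H$. A curve $Y$ on such a model is \emph{contracted} if $H\cdot Y=0$.

\section{Preliminaries}\label{sec:prel}

We may assume that the coefficients of $F$ are algebraically independent over $\mathbb Q$. Any finite collection of varieties and morphisms attached to $X$ then spreads out to a family over a smooth variety $B$ with an \'etale map $B\to R_d$. The family is defined over a countable field, and the given collection is its fibre over a generic point $b\in B$ lying over $F$. So we may shrink $B$ freely, and $T_bB=R_d$.

\subsection{Genus bounds}
Recall the following results.

\begin{thm}\label{thm:known}
{\rm(\cite{Cl,Ein} for (i); \cite[Thm.~1.7]{Ch}, \cite[Cor.~4]{PR} for (ii))}
Let $\nu:Y\to\PP^r$ be a non-constant morphism from a smooth projective curve of genus $q$, and let $y=\deg\nu^*\cO(1)$.

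{\rm(i)} If $\nu(Y)\subset X$, then $2q-2\ge(d-2r+1)y$.

{\rm(ii)} If $\nu(Y)\not\subset X$, then $2q-2+\#\nu^{-1}(X)\ge(d-2r)y$.
\end{thm}

These are stated for $\nu$ birational onto its image; the general case follows from Hurwitz's formula. A curve of degree $e$ has $2g-2\le e(e-3)$, so by (i)
\begin{equation}\label{eq:mindeg}
\text{every curve on $X$ has degree at least $d-2r+4$.}
\end{equation}

We need a variant of (ii) for surfaces, in which the contracted curves play no role. The proof uses the twisted vector fields of \cite{PR,Vo2}.

\begin{lem}\label{lem:adj}
Let $\phi:S\to\Sigma$ be a desingularization of a surface $\Sigma\not\subset X$. Let $\Delta$ be the reduced sum of the non-contracted components of $\phi^*X$. Then $K_S+\Delta-(d-2r+1)H$ is linearly equivalent to an effective divisor.
\end{lem}

\begin{proof}
Spread $\phi$ out to $\Phi:\mathcal S\to\PP^r\times B$, with $\mathcal S$ smooth over $B$, and set $m=\dim B$. Let $\cX\subset\PP^r\times B$ be the universal hypersurface and $\mathcal T=T_{\PP^r\times B}(-\log\cX)$. The action of ${\rm GL}_{r+1}$ on $\PP^r\times R_d$ gives sections of $\mathcal T$. Writing $\partial_G$ for the constant vector field on $R_d$ given by $G\in R_d$, we also have the sections
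$$x_i\partial_{x_jA}-x_j\partial_{x_iA},\qquad A\in R_{d-1},$$
of $\mathcal T(1)$. At a point $(x,b')\notin\cX$ the latter span the hyperplane of $R_d$ of forms vanishing at $x$. The former surject onto $T_x\PP^r$, and include the Euler field of $R_d$, which is not in this hyperplane. So $\mathcal T(1)$ is generated by global sections off $\cX$, and the same holds for
$$\textstyle\bigwedge^{r-2}(\mathcal T(1))\cong\Omega^{m+2}_{\PP^r\times B}(\log\cX)\otimes\cO(2r-1-d).$$

Since $\Phi$ is an immersion at a general point of $S$, this sheaf has a section $\omega$ such that $\Phi^*\omega$ does not vanish at that point. Locally $\omega=\frac{dz}z\wedge\alpha+\beta$, where $z$ is an equation of $\cX$ and $\alpha,\beta$ are regular. Hence the top form $\Phi^*\omega$ has at most a simple pole along each component $\mathcal E$ of $\Phi^{-1}(\cX)$, with residue a multiple of $\Phi^*\alpha|_{\mathcal E}$. If $\mathcal E$ is swept out by contracted curves, then $\dim\Phi(\mathcal E)=m$, whereas $\alpha$ is an $(m+1)$-form. In this case the residue vanishes and there is no pole. Restricting to $S$ we get the assertion.
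\end{proof}

\subsection{Linear series on curves of $X$}
Let $C\subset X$ be a curve of degree $e$ and genus $g$, with normalization $\widetilde C$.

\begin{lem}\label{lem:cast}
If $M$ is a line bundle on $\widetilde C$ of degree at most $te$, with $t\ge1$, then $h^0(M)\lesssim t^2e/d$.
\end{lem}

\begin{proof}
We may assume $h^0(M)>0$. Then $|M(1)|$ maps $\widetilde C$ birationally onto a non-degenerate curve of degree at most $(t+1)e$ in $\PP^s$. Here $s\ge h^0(M)+1$, since $C$ is not a line. Castelnuovo's bound gives $2g\le(t+1)^2e^2/(s-1)$, and $de\lesssim g$ by Theorem \ref{thm:known}.
\end{proof}

\begin{lem}\label{lem:hilb}
{\rm(i)} One has $h_C(k)\ge(k/d)^rh_C(d)$ for $0\le k\le d$.

{\rm(ii)} One has $\min\{d^3,de\}\lesssim h_C(d)$.
\end{lem}

\begin{proof}
(i) It suffices to recall that $h_C(k)/\binom{k+r}r$ is non-increasing. To see this, choose a monomial $x^a$ of degree $k$ uniformly at random and multiply it by $x_i$ with probability $(a_i+1)/(k+r+1)$. The result is uniformly distributed in degree $k+1$. So the proportion of monomials lying in an initial ideal of $C$ is non-decreasing.

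(ii) Set $k=\lfloor d/2r\rfloor$. Let $W$ be an irreducible component containing $C$ of the zero locus of $I_C(k)$. Then $h_C(d)\ge h_C(k)=h_W(k)$. If $\dim W\ge3$, this is at least $\binom{k+3}3$.

Suppose that $W$ is a surface, of degree $w$. Projecting it birationally onto a surface of degree $w$ in $\PP^3$, we find
$$h_W(k)\ge\sum_{0\le i<\min\{w,k\}}\binom{k-i+2}2\ge\frac{k^2}6\min\{w,k\}.$$
If $W\not\subset X$ then $w\ge e/d$, and if $W\subset X$ then $w\ge k$ by \eqref{eq:mindeg}. In both cases we are done.

Finally, suppose $W=C$. Let $\Pi$ be a general hyperplane, and $\mathfrak a\subset\cO_\Pi$ the ideal generated by $I_C(k)$. The $e$ points of $C\cap\Pi$ are isolated zeros of $\mathfrak a$, hence of the multiplier ideal $\mathcal J(\mathfrak a^{r-1})$. By Nadel vanishing \cite[\S9.4]{Laz}, $H^1(\Pi,\mathcal J(\mathfrak a^{r-1})(l))=0$ for $l\ge(r-1)k$. So for $l\ge d/2$ these points impose independent conditions on forms of degree $l$, and $h_C(l)-h_C(l-1)\ge e$. Thus $h_C(d)\ge de/2$.
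\end{proof}

\section{Intersections with a surface}\label{sec:surf}

In this section we prove the following theorem. Note that $X$ is chosen first, and $\Sigma$ afterwards.

\begin{thm}\label{thm:surf}
There are constants $\epsilon_1,\kappa_1>0$ with the following property. Let $\Sigma\subset\PP^r$ be any surface with $\tau\le\epsilon_1d$. Then $\Sigma\not\subset X$, and the pull-back of $X$ to the normalization of $\Sigma$ is the sum of an irreducible curve $\Gamma_1$ and an effective Weil divisor $\Xi$, with
\begin{equation}\label{eq:surf}
H\cdot\Xi\le\kappa_1\frac{\tau^2n}d\qquad\text{and}\qquad g(\Gamma_1)\ge\gamma(n,\pi)-\kappa_1\tau^2n.
\end{equation}
If moreover $\tau^2n\le\epsilon_1d^2$, then $\Xi=0$ and $g(\Gamma_1)\le\gamma(n,\pi)$.
\end{thm}

We will take $\epsilon_1<1$ and $2\kappa_1\epsilon_1\le1$. Then $H\cdot\Xi<nd/2$, and we call $\Gamma_1$ the \emph{main component}.

If $\Sigma\subset X$, Theorem \ref{thm:known} applied to a hyperplane section gives $\tau>d/2-r$. So $\Sigma\not\subset X$ when $\epsilon_1$ is small.

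\subsection{Strategy of the proof}
Let $\phi_0:S_0\to\Sigma$ be the minimal desingularization of the normalization of $\Sigma$, and $K=K_{S_0}$. By minimality, $K\cdot E\ge0$ for every contracted curve $E$. By the cone theorem, every $K$-negative extremal ray is spanned by a curve $Y$ with $-3\le K\cdot Y<0$, and such a curve is not contracted. Hence
\begin{equation}\label{eq:K3H}
K+3H\ \text{ is nef,}\qquad(K+3H)\cdot H=2\tau n-2 .
\end{equation}

Write $\phi_0^*X=\Gamma_0+D_0$, where $\Gamma_0$ is the sum (a priori possibly zero) of the non-contracted components of multiplicity one. Let $\rho:S\to S_0$ be obtained by blowing up singular points of $\Gamma_0$, and of its successive proper transforms, until the proper transform $\Gamma$ is smooth. Let $E_i$ be the total exceptional divisors, and $m_i\ge2$ the multiplicities of the points blown up. We use the same symbol for a class on $S_0$ and for its pull-back to $S$. The pull-back of $X$ to $S$ is $\Gamma+D\sim dH$, and
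$$D=\rho^*D_0+\sum m_iE_i,\qquad K_S=K+\sum E_i .$$

By the Hodge index theorem, the form
$$\langle M,M'\rangle:=\frac{(M\cdot H)(M'\cdot H)}n-M\cdot M'$$
on real divisors on $S$ is positive semidefinite. Let $\|\cdot\|$ be the associated seminorm. Then $\|H\|=0$, and
\begin{equation}\label{eq:norm}
\|M\|\le\frac{M\cdot H}{\sqrt n}\qquad\text{if $M$ is nef.}
\end{equation}
The loss of genus is governed by $\|D\|$. We will bound it by finding a nef divisor of small degree which stays nef after subtracting $D$.

\subsection{A nef divisor}
Let $A$ be the $\mathbb Q$-divisor on $S_0$, supported on the contracted curves, such that $(K+A)\cdot E=0$ for all contracted curves $E$. Since $A\cdot E\le0$ for all such $E$, the divisor $A$ is effective. So $K+A+3H$ is nef by \eqref{eq:K3H}. We set
$$L:=(K+3H)+(K+A+3H)+\tau H .$$
This is a sum of three nef divisors, and $L\cdot H\lesssim\tau n$.

\begin{lem}\label{lem:small}
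Let $Y\subset S_0$ be a non-contracted curve of genus $q$ with $y=H\cdot Y\lesssim\tau n$. Let $E_{\rm con}$ be the reduced sum of the contracted curves of $S_0$. Then
$$2q-2\lesssim L\cdot Y\qquad\text{and}\qquad E_{\rm con}\cdot Y\lesssim L\cdot Y.$$
\end{lem}

\begin{proof}
One has $Y^2\le y^2/n\lesssim\tau y$, so the first assertion follows by adjunction.

Write $E_{\rm con}=E'+E''$, where $E'$ consists of the components $E$ with $K\cdot E>0$, and $E''$ of the $(-2)$-curves. A component $E$ of $E'$ has $-E^2\le K\cdot E+2\le3K\cdot E$. If $a$ is its coefficient in $A$, then $-K\cdot E=A\cdot E\ge aE^2$, so $a\ge1/3$. Hence
$$E'\cdot Y\le3A\cdot Y\le3(K+A+3H)\cdot Y.$$
Next, let $Z$ be the sum of the components of $E''$ which meet $Y$, and $u=Z\cdot Y=E''\cdot Y$. There are at most $u$ such components, so $Z^2\ge-2u$. The index theorem gives
$$y^2/n\ge(Y+\tfrac12Z)^2\ge Y^2+u/2\ge-K\cdot Y-2+u/2,$$
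whence $u\lesssim L\cdot Y$.
\end{proof}

\begin{prop}\label{prop:nef}
There is a constant $c>0$ such that $cL-D$ is nef. Moreover, $H\cdot D\lesssim\tau n$ and $d\,H\cdot D\lesssim L\cdot D$.
\end{prop}

\begin{proof}
Let $\Delta'$ be the reduced sum of the non-contracted components of $D$. By Lemma \ref{lem:adj} the class
$$K+\sum E_i+\Delta'-D+(2r-1)H$$
is effective. So is the divisor $D-2\sum E_i-2\Delta'$, because $m_i\ge2$ and the non-contracted components of $D_0$ are multiple. Adding it to twice the previous class, we find an effective divisor
$$\Theta\sim2K+(4r-2)H-D.$$
In particular $H\cdot(\Theta+D)\lesssim\tau n$. So Lemma \ref{lem:small} applies to the image in $S_0$ of any non-contracted component of $\Theta+D$.

We claim that $D\cdot Y\lesssim L\cdot Y$ for every curve $Y\subset S$. If $Y$ is not a component of $\Theta$, this follows from $\Theta\cdot Y\ge0$. So let $Y$ be a component of $\Theta+D$, of genus $q$ and degree $y=H\cdot Y$. There are four cases.

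\smallskip
(a) \emph{$Y$ is contracted.} Then $D\cdot Y=-\Gamma\cdot Y\le0$.

\smallskip
(b) \emph{$Y$ is a component of $\Delta'$.} By Theorem \ref{thm:known}(i) and Lemma \ref{lem:small},
\begin{equation}\label{eq:caseb}
D\cdot Y=dy-\Gamma\cdot Y\le dy\le2q-2+(2r-1)y\lesssim L\cdot Y.
\end{equation}

(c) \emph{$Y$ is a component of $\Gamma$.} Since $\Gamma$ is smooth, $Y^2=\Gamma\cdot Y=dy-D\cdot Y$. Furthermore $2\sum E_i\cdot Y\le D\cdot Y$, because $\rho^*D_0\cdot Y\ge0$. By Theorem \ref{thm:known}(i) and adjunction,
$$(d-2r+1)y\le2q-2\le dy+K\cdot Y-\tfrac12D\cdot Y.$$
Hence $D\cdot Y\le2K\cdot Y+(4r-2)y\lesssim L\cdot Y$.

\smallskip
(d) \emph{$Y$ is not contracted and is not a component of $\Gamma+D$.} Let $\sum a_pp$, with all $a_p\ge1$, be the pull-back of $\Gamma+D$ to the normalization of $Y$. By Theorem \ref{thm:known}(ii) and Lemma \ref{lem:small},
$$\sum(a_p-1)\le2q-2+2ry\lesssim L\cdot Y.$$
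The points with $a_p\ge2$ contribute at most twice this amount to $D\cdot Y$. A point with $a_p=1$ contributes only if it lies on a component of $D$ of multiplicity one. Such a component is the proper transform of a contracted curve of $S_0$. So the number of these points is at most $E_{\rm con}\cdot\rho(Y)\lesssim L\cdot Y$.

\smallskip
This proves the claim. The last assertion follows by summing the inequalities $dy\lesssim L\cdot Y$ of \eqref{eq:caseb} with the multiplicities of $D$, since $L$ is nef.
\end{proof}

\subsection{End of the proof}
By Proposition \ref{prop:nef}, \eqref{eq:K3H} and \eqref{eq:norm}, the seminorms of $K$, $L$ and $cL-D$ are all $\lesssim\tau\sqrt n$. Hence
\begin{equation}\label{eq:D}
\|\Gamma\|=\|D\|\lesssim\tau\sqrt n .
\end{equation}
It follows that
$$d\,H\cdot D\lesssim L\cdot D\le\frac{(L\cdot H)(D\cdot H)}n+\|L\|\,\|D\|\lesssim\tau^2n .$$
In particular, $H\cdot\Gamma\ge nd/2$ if $\epsilon_1$ is small.

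Let $\Gamma=\Gamma'+\Gamma''$ be any decomposition into effective divisors, of degrees $e'$ and $e''$. Since $\Gamma'\cdot\Gamma''=0$, we have
\begin{equation}\label{eq:split}
\|\Gamma'\|^2+\|\Gamma''\|^2+\frac{2e'e''}n=\|\Gamma\|^2\lesssim\tau^2n .
\end{equation}
Suppose that all components of $\Gamma$ have degree less than $\frac12H\cdot\Gamma$. Then we can choose $e',e''\ge\frac14H\cdot\Gamma\ge nd/8$, which contradicts \eqref{eq:split} for $\epsilon_1$ small. So there is a component $\Gamma_1$ of degree $e_1\ge nd/4$. Applying \eqref{eq:split} with $\Gamma'=\Gamma_1$, we get
$$\|\Gamma_1\|\lesssim\tau\sqrt n\qquad\text{and}\qquad nd-e_1=e''+H\cdot D\lesssim\tau^2n/d .$$
The latter is the first inequality in \eqref{eq:surf}. Furthermore,
$$2g(\Gamma_1)-2\ge\Gamma_1^2+K\cdot\Gamma_1\ge\frac{e_1^2+e_1K\cdot H}n-\|\Gamma_1\|^2-\|K\|\,\|\Gamma_1\| .$$
Since $|K\cdot H|\lesssim dn$, replacing $e_1$ with $nd$ changes the first term by $\lesssim\tau^2n$, and turns it into $d^2n+dK\cdot H=2\gamma(n,\pi)-2$. This gives the second inequality in \eqref{eq:surf}. The constant $\kappa_1$ is not affected by decreasing $\epsilon_1$, so we may assume $2\kappa_1\epsilon_1\le1$.

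If $\tau^2n\le\epsilon_1d^2$, then $H\cdot\Xi\le d/2$, so $\Xi=0$ by \eqref{eq:mindeg}. In this case $\Gamma_1$ is a member of $|dH|$ on the normalization of $\Sigma$, and its arithmetic genus is $\gamma(n,\pi)$. Theorem \ref{thm:surf} is proved. \qed

\begin{rem}
The order $d^2$ in the last assertion of Theorem \ref{thm:surf} is optimal. Take a smooth plane section $Y$ of $X$, a general line $\ell$, and a morphism $Y\to\ell$ of degree $d^2$. The lines joining corresponding points form a scroll $\Sigma$ with $n=d^2+d$ and $\tau<2$. The intersection $X\cap\Sigma$ contains $Y$ and is reducible. For the error term $\tau^2n$, see Remark \ref{rem:sharp}.
\end{rem}

\section{Curves of low genus}\label{sec:curves}

In this section we show that Theorem \ref{thm:surf} applies to the curves we are interested in.

\begin{thm}\label{thm:str}
There is a constant $\epsilon_2>0$ with the following property. Let $C\subset X$ be a curve of degree $e$ and genus $g$, and let $t\ge1$ be such that
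$$2g-2\le(d+t)e\qquad\text{and}\qquad t^2e\le\epsilon_2\,h_C(d).$$
Then there is a surface $\Sigma$ with $\tau\le\min\{t+5,\epsilon_1d\}$ whose main component maps birationally onto $C$.
\end{thm}

Write $h=h_C$. Since $h(d)\le de+1$, we have $t^2\le2\epsilon_2d$. We set
$$\eta=\frac{\epsilon_1}8,\qquad\eta'=\frac{(\eta/2)^r}{8r},\qquad k=\lfloor\eta d\rfloor,\qquad j=\lfloor\eta'd\rfloor .$$

\subsection{The normal bundle}
Let $f:\widetilde C\to\PP^r$ be the normalization of $C$, and let $N'$ be the normal sheaf of $f$ modulo its torsion. Since $X$ is smooth, we have an exact sequence of vector bundles on $\widetilde C$
\begin{equation}\label{eq:normal}
0\longrightarrow N\longrightarrow N'\stackrel{dF}{\longrightarrow}\cO(d)\longrightarrow0 .
\end{equation}
Here $N$ has rank $r-2$, and
$$\deg N\le(r+1)e+2g-2-de\le(t+r+1)e.$$
Spread $f$ out to a morphism $\cC\to\PP^r$, where $\cC\to B$ is a smooth family of curves. Up to sign, its characteristic map is a linear map
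$$\sigma:R_d\to H^0(N')\qquad\text{with}\qquad dF(\sigma(G))=G|_{\widetilde C}.$$

\begin{lem}\label{lem:N1}
One has $h^0(N(1))\lesssim t^2e/d$.
\end{lem}

\begin{proof}
We recall why $N(1)$ is globally generated. A vector $v$ in the fibre of $N$ at a point $x$ is induced by a linear vector field $\theta$ on $\PP^r$. The form $G=\theta(F)$ vanishes at $f(x)$, and $\theta-\sigma(G)$ is a section of $N$. It remains to account for $\sigma(G)(x)$. Now $G$ is a sum of products $\ell'A$, with $\ell'$ a linear form vanishing at $f(x)$. If $\ell$ is a linear form not vanishing there, then $\ell\sigma(\ell'A)-\ell'\sigma(\ell A)$ is a section of $N(1)$ whose value at $x$ is a non-zero multiple of $\sigma(\ell'A)(x)$.

Choose $r-2$ generically independent sections of $N(1)$. Taking wedge products with all but one of them embeds $N(1)$ in $\det(N(1))^{\oplus(r-2)}$. Since $\deg N(1)\le(t+2r-1)e$, Lemma \ref{lem:cast} gives the assertion.
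\end{proof}

By Lemmas \ref{lem:hilb}(i) and \ref{lem:N1}, we can choose $\epsilon_2$ so that
\begin{equation}\label{eq:choice}
d\,h^0(N(1))<h(j).
\end{equation}
The next lemma says that \eqref{eq:normal} nearly splits.

\begin{lem}\label{lem:split}
There are $A\in R_j\setminus I_C(j)$ and $s\in H^0(N'(j-d))$ such that $dF(s)=A|_{\widetilde C}$.
\end{lem}

\begin{proof}
Let $\xi\in H^1(N(-d))$ be the class of the extension \eqref{eq:normal}. The existence of $\sigma$ means that $G\xi=0$ for all $G\in R_d$. Set $l=d-j$, and choose coordinates so that $x_0,x_1$ have no common zero on $C$. The monomials of degree $l$ in $x_0,x_1$ give an exact sequence $0\to\cO(-l)\to\cO^{\oplus(l+1)}\to\cO(1)^{\oplus l}\to0$ on $\PP^1$. Pulling it back and tensoring with $N$, we get the exact sequence
$$H^0(N(1))^{\oplus l}\longrightarrow H^1(N(-l))\longrightarrow H^1(N)^{\oplus(l+1)}.$$
The second map kills $R_j\xi$. So $\dim R_j\xi\le l\,h^0(N(1))<h(j)$ by \eqref{eq:choice}. Hence $A\xi=0$ for some $A\notin I_C(j)$, which is the assertion.
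\end{proof}

Let $\cL\subset N'$ be the line subbundle generically spanned by $s$. Note that $dF$ is non-zero on $\cL$. We set
$$V:=\{G\in R_d\mid\sigma(G)\in H^0(\cL)\},\qquad\mu:=\dim R_d/V .$$

\begin{lem}\label{lem:mu}
One has $2\mu<h(k)$.
\end{lem}

\begin{proof}
The subspace $U=A\cdot R_{d-j}+I_C(d)$ of $R_d$ has codimension $h(d)-h(d-j)$, which is at most $rj\,h(d)/d$ by Lemma \ref{lem:hilb}(i). The formula $G\mapsto\sigma(G)-(G/A)s$ defines a linear map $U\to H^0(N)$, whose kernel is contained in $V$. By \eqref{eq:choice}, $h^0(N)\le h(d)/d$. Therefore
$$2\mu\le\frac{2(rj+1)}d\,h(d)\le4r\eta'h(d)<(\eta/2)^rh(d)\le h(k).\qedhere$$
\end{proof}

\subsection{Construction of the surface}
Let $p_1,\dots,p_\mu$ be very general points of $\widetilde C$, and set
$$V_0:=\{G\in R_d\mid\sigma(G)(p_i)=0\ \text{ for all }i\}.$$
The image of $R_d$ in $H^0(N'/\cL)$ has dimension $\mu$, so none of its non-zero elements vanishes at all the $p_i$. Thus $V_0\subset V$. Since $\cL$ has rank one, $V_0$ has codimension at most $2\mu$ in $R_d$. By Lemma \ref{lem:mu}, $V_0\not\subset I_C(d)$. We claim that
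\begin{equation}\label{eq:base}
\text{the base divisor of $V_0$ on $\widetilde C$ has degree at most $ke$.}
\end{equation}
Indeed, let $\ell$ be a linear form which vanishes at no base point. By Lemma \ref{lem:mu}, some element of $V_0$ restricts to $\ell^{d-k}A'$ on $C$, with $A'\in R_k\setminus I_C(k)$. The base divisor is then contained in the divisor of $A'$.

Let $\cC^\mu$ be the $\mu$-fold fibre product of $\cC$ over $B$, with its evaluation map to $(\PP^r)^\mu$. The point $u=(b,p_1,\dots,p_\mu)$ is generic in $\cC^\mu$. Let $\Lambda$ be the component through $u$ of the fibre of the evaluation map. It parametrizes curves of our family passing through $f(p_1),\dots,f(p_\mu)$. The point $u$ is generic in $\Lambda$ and, by generic smoothness, the projection to $B$ identifies $T_u\Lambda$ with $V_0$.

Consider the induced family $\cC_\Lambda\to\Lambda$ and the map $\cC_\Lambda\to\PP^r$. At a general point of $\widetilde C$, the sections in $\sigma(V_0)$ span exactly the fibre of $\cL$. So the differential of this map has generic rank $2$, and the closure of its image is a surface $\Sigma\supset C$. It is not contained in $X$, because $dF$ is non-zero on $\cL$.

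Let $S_0$, $K$, $n$, $\pi$, $\tau$ be attached to $\Sigma$ as in \S\ref{sec:surf}. We may assume $\Lambda$ smooth. The indeterminacy locus of $\cC_\Lambda\dashrightarrow S_0$ has codimension at least $2$, so it does not dominate $\Lambda$. Hence this map is regular along $\widetilde C$, and restricts to a lifting $f_0:\widetilde C\to S_0$ of $f$. The image $C_0$ of $f_0$ maps birationally onto $C$.

\subsection{The invariants of the surface}
The characteristic map $V_0\to H^0(N')$ factors through the sections of the normal sheaf $N_{f_0}$, which has rank one. So the image of $N_{f_0}\to N'\to\cO(d)$ contains the subsheaf generated by $V_0$. By adjunction and \eqref{eq:base},
$$C_0^2\ge2g-2-K\cdot C_0=\deg N_{f_0}\ge(d-k)e .$$
Hence $K\cdot C_0\le(t+k)e$. The index theorem gives $nC_0^2\le e^2$, so that
\begin{equation}\label{eq:en}
(d-k)n\le e\le dn .
\end{equation}
For nef divisors $M,M'$, the index theorem applied to the orthogonal complement of $C_0$ gives $(M\cdot M')\,C_0^2\le2(M\cdot C_0)(M'\cdot C_0)$. With $M=K+3H$ and $M'=H$ this yields
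$$2\tau n-2\le\frac{2(t+k+3)e}{d-k}\le4(t+k+3)n .$$
Thus $\tau\le2(t+k)+7\le\epsilon_1d$, and Theorem \ref{thm:surf} applies to $\Sigma$. By \eqref{eq:en}, $e>nd/2$, so $C_0$ is the proper transform of the main component. Finally, from \eqref{eq:surf}, $\pi=(\tau-1)n$ and $2\kappa_1\tau\le d$ we deduce
$$(d+t)nd\ge2g-2\ge nd(d-1)+2d(\pi-1)-\tau nd\ge(d+\tau-5)nd .$$
Hence $\tau\le t+5$, and Theorem \ref{thm:str} is proved. \qed

\section{The genus bound}\label{sec:main}

We can now prove the results announced in the Introduction.

\begin{thm}\label{thm:main}
For every $r\ge3$ there are $\epsilon,\kappa>0$ such that the following holds. Let $X\subset\PP^r$ be a very general hypersurface of sufficiently large degree $d$, and let $C\subset X$ be an irreducible curve of degree $e$ and geometric genus $g$. If $e\le\epsilon d^3$, or if $e\le\epsilon\,h_C(d)$, then
$$2g-2\ge(d-1)e-2d-\kappa\,\frac ed .$$
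\end{thm}

\begin{proof}
We may assume $2g-2\le(d+1)e$. If $\epsilon$ is small, Lemma \ref{lem:hilb}(ii) shows that $e\le\epsilon_2h_C(d)$ in both cases. Theorem \ref{thm:str} with $t=1$ gives a surface with $\tau\le6$ and $e\le nd\le2e$. By \eqref{eq:surf},
$$2g-2\ge nd(d-1)-2d-72\kappa_1n\ge(d-1)e-2d-144\kappa_1e/d.\qedhere$$
\end{proof}

\begin{exa}\label{ex:cone}
Let $\Sigma$ be a cone over a plane curve of degree $n$ and genus $\pi$. Let $S$ be the associated ruled surface, and $E$ the section contracted to the vertex. Then $E^2=-n$ and $K_S\cdot E=2\pi-2+n$. By Bertini's theorem, a general hypersurface of degree $d$ through the vertex cuts out on $S$, besides $E$, a smooth, irreducible curve in $|dH-E|$. Its genus is $\gamma(n,\pi)-(n+\pi-1)$. Since the vertex can be any point of $\PP^r$, such curves exist on $X$. For $\pi=0$ and every $n\ge1$ we get a curve on $X$ with
$$e=nd\qquad\text{and}\qquad2g-2=(d-1)e-2d-2\,\frac ed+2 .$$
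So the inequality of Theorem \ref{thm:main} is optimal up to the value of $\kappa$.
\end{exa}

\begin{thm}\label{thm:ci}
There is a constant $\epsilon>0$ such that the following holds. Let $C\subset X$ be a curve of degree $e$ and genus $g$, and let $t\ge1$ satisfy
$$2g-2\le(d+t)e,\qquad t^2\le\epsilon d,\qquad t^2e\le\epsilon d^3 .$$
Then $C=X\cdot\Sigma$ as cycles, where $\Sigma$ is a surface of degree $n=e/d$ and sectional genus $\pi\le(t+4)n$. Moreover,
$$0\le\gamma(n,\pi)-g\le\kappa_1\frac{(n+\pi)^2}n .$$
\end{thm}

\begin{proof}
By Lemma \ref{lem:hilb}(ii), Theorem \ref{thm:str} applies if $\epsilon$ is small. It gives a surface with $\tau\le t+5\le6t$ and $n\le2e/d$. Then $\tau^2n\le72\epsilon d^2$, and we conclude by the last assertion of Theorem \ref{thm:surf}.
\end{proof}

\section{The gap intervals}\label{sec:gaps}

In this section $r=3$. By the Noether--Lefschetz theorem, every curve on $X$ belongs to $|\cO_X(n)|$ for some $n\ge1$. Setting $p_n=\binom{n-1}2$, its arithmetic genus is
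$$g_{d,n}=\gamma(n,p_n)=\frac{nd(d+n-4)}2+1 .$$
Following \cite{CFZ}, a \emph{gap} is a non-negative integer which is not the genus of a curve on $X$, and a \emph{gap interval} is a maximal set of consecutive gaps. We say that a gap interval is \emph{long} if it has at least $d/2$ elements. Cones over plane curves show that $\gamma(n,\pi)$ is not a gap for $0\le\pi\le p_n$.

\begin{thm}\label{thm:gaps}
There are constants $c_1,c_2>0$ such that the following hold for $d$ large.

{\rm(i)} For every $1\le n\le\sqrt d$ there is an integer $\delta$, with $n<\delta\le c_2n$, such that $[\,g_{d,n}+1,\ \gamma(n+1,0)-\delta\,]$ is a gap interval.

{\rm(ii)} The number of long gap intervals lies between $c_1d^{5/4}$ and $c_2d^{5/4}$.
\end{thm}

For $n=1$, the interval in (i) is the one of \cite[Thm.~4.1]{CFZ}, where it is shown that $\delta=10$.

\subsection{Existence of gaps}\label{ssec:exist}
Let $0\le n\le2\sqrt d$. A curve in $|\cO_X(m)|$ with $m>n$ has genus
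\begin{equation}\label{eq:next}
g\ge\gamma(n+1,0)-\kappa(n+1).
\end{equation}
For $m\le\epsilon d^2$ this follows from Theorem \ref{thm:main}, since $\gamma(m,0)-\kappa m$ increases with $m$. For larger $m$ it follows from Theorem \ref{thm:known}(i). If $1\le n\le\sqrt d$, then
$$\gamma(n+1,0)-g_{d,n}=d\Big(\frac{d-1}2-p_n\Big)\ge d^{3/2}.$$
Neither $g_{d,n}$ nor, by Example \ref{ex:cone}, $\gamma(n+1,0)-n$ is a gap. This proves (i).

Next, let $\frac14\sqrt d\le n\le\frac12\sqrt d$, and let $\pi\ge1$ satisfy
\begin{equation}\label{eq:pi}
\kappa_1(n+\pi)^2/n\le d/3 .
\end{equation}
Then $\pi\le p_n$, and there are at least $c_1d^{5/4}$ such pairs $(n,\pi)$. Suppose that a curve $C\in|\cO_X(m)|$ has genus $g$ with $\gamma(n,\pi-1)<g<\gamma(n,\pi)$. By Theorem \ref{thm:known}(i), $g$ lies in $[\frac12md(d-5)+1,\,g_{d,m}]$. Since $n(n+1)<d-5$, this interval for $m=n$ is disjoint from those for $m\ne n$. It contains $[\gamma(n,0),g_{d,n}]$, so $m=n$.

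Thus $C$ is cut out by a surface $\Sigma$ of degree $n$ and of some sectional genus $\pi'\le p_n$, and $C\not\subset{\rm Sing}(\Sigma)$. Since $\tau\le n$, Theorem \ref{thm:surf} gives
$$\gamma(n,\pi')-\kappa_1(n+\pi')^2/n\le g\le\gamma(n,\pi').$$
The right-hand inequality shows that $\pi'\ge\pi$. The left-hand side increases with $\pi'\in[0,p_n]$, so $g\ge\gamma(n,\pi)-d/3$ by \eqref{eq:pi}. Hence there is a long gap interval between the non-gaps $\gamma(n,\pi)-d$ and $\gamma(n,\pi)$. Distinct pairs $(n,\pi)$ give distinct intervals, and the lower bound in (ii) follows.

\subsection{Ranges without gaps}
For the upper bound we need large families of surfaces with prescribed sectional genus.

\begin{lem}\label{lem:family}
If $2n<\pi\le p_n$, there is a linear system of surfaces of degree $n$ in $\PP^3$, of dimension at least $\pi^2/9n$, whose general member is irreducible of sectional genus $\pi$.
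\end{lem}

\begin{proof}
Set $q_k=p_n-\binom{n-k}2=\sum_{i=2}^k(n-i)$, and let $k\le n-1$ be minimal with $q_k\ge\pi$. Then $k-1\ge\pi/n$, so $k\ge4$. Moreover $q_k-\pi<n-k$. Write $q_k-\pi=3\alpha+\beta$ with $0\le\beta\le2$. Fix a polynomial $u(x)$ of degree $n$ with $\alpha$ triple roots, $\beta$ double roots, and all other roots simple. Consider the surfaces with affine equation
$$u(x)+y^3P(x,y,z)=0,$$
where $P$ has total degree at most $n-3$, and degree at most $k-3$ in $(y,z)$.

The base locus consists of the lines $y=u(x)=0$ and of one line at infinity. By Bertini's theorem, the section of the general member by a general plane is irreducible, and smooth off these lines. It has an ordinary $(n-k)$-fold point at infinity, $\alpha$ ordinary triple points and $\beta$ ordinary cusps. So its genus is $q_k-3\alpha-\beta=\pi$. The dimension of the system is
$$\sum_{i=0}^{k-3}(i+1)(n-2-i)=\binom{k-1}2\Big(n-\frac{2k}3\Big)\ge\frac{n(k-1)^2}9\ge\frac{\pi^2}{9n}.\qedhere$$
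\end{proof}

The next lemma is in the spirit of \cite[Thm.~3.1]{CC}, which deals with complete linear systems.

\begin{lem}\label{lem:tang}
Let $\cF$ be a linear system of surfaces of degree $n$ in $\PP^3$ whose general member is irreducible of sectional genus $\pi$. If $0\le\delta\le\min\{\dim\cF,\,d^2/50\}$, then some irreducible member of $\cF$ of sectional genus $\pi$ cuts out on $X$ a curve of genus $\gamma(n,\pi)-\delta$.
\end{lem}

\begin{proof}
Let $\Sigma=\{P=0\}$ be general in $\cF$, and let $Z=\{z_1,\dots,z_\delta\}$ be a general subset of $\Sigma$. Then $Z$ imposes independent conditions on $\cF$. It also does so on $R_{k-1}$, where $k=\lfloor d/4\rfloor$, because $h_\Sigma(k-1)\ge\binom{k+1}2\ge\delta$. Hence $Z$ is cut out by $I_Z(k)$. Using cubes of forms which separate the points of $Z$, we see that the $2$-jets at $Z$ of a form of degree $d$ can be prescribed arbitrarily.

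So the forms $F'\in R_d$ whose restriction to $\Sigma$ is singular along $Z$ make up a subspace of codimension $3\delta$. The general one is smooth along $Z$, and its restriction has a node at each $z_i$. The subspace contains $I_Z(k)^2R_{d-2k}$. By Bertini's theorem, the general $F'$ therefore cuts out on a desingularization of $\Sigma$ an irreducible curve with no further singularity. This curve has genus $\gamma(n,\pi)-\delta$ and maps birationally onto its image.

It remains to see that the irreducible family of such triples $(\Sigma,Z,F')$ dominates $R_d$. Write $dP=\lambda_i\,dF'$ at $z_i$, in affine coordinates. Given $G\in R_d$, choose a form $Q$ in the vector space defining $\cF$ with $Q(z_i)=\lambda_iG(z_i)$ for all $i$. The non-degenerate critical point $z_i$ of $F'|_\Sigma$ deforms to a critical point of $F'+sG$ on $\{P+sQ=0\}$. The derivative at $s=0$ of the critical value is $G(z_i)-Q(z_i)/\lambda_i=0$. So $G$ lifts to a tangent vector to the family of triples, and the projection to $R_d$ is dominant.
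\end{proof}

\begin{rem}\label{rem:sharp}
Example \ref{ex:cone} for $\pi\le2n$, and Lemmas \ref{lem:family} and \ref{lem:tang} for $\pi>2n$, show that the error term $\tau^2n$ in Theorem \ref{thm:surf} has the right order for all $n$ and $\pi\le p_n$ with $\tau^2n\le\epsilon_1d^2$.
\end{rem}

We can now finish the proof of Theorem \ref{thm:gaps}. Set $\pi_n=\lceil3\sqrt{nd}\,\rceil$. By Lemmas \ref{lem:family} and \ref{lem:tang},
\begin{equation}\label{eq:window}
[\gamma(n,\pi-1),\gamma(n,\pi)]\ \text{ contains no gap if $n\le d$ and $\pi_n\le\pi\le p_n$.}
\end{equation}
For $2\sqrt d\le n<d$ one has $p_n\ge\frac{d-1}2+\pi_{n+1}$, i.e., $g_{d,n}\ge\gamma(n+1,\pi_{n+1})$. So $[g_{d,n},g_{d,n+1}]$ contains no gap. By \cite[Thm.~2.4]{CFZ}, every gap is less than $\frac16d(d-1)(5d-19)<g_{d,d}$. Hence every gap is less than $g_{d,n_0}$, where $n_0=\lceil2\sqrt d\,\rceil$. It follows that every gap interval is contained in one of the following:

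\smallskip
(a) $[0,\gamma(1,0)]$, or $[g_{d,n},\gamma(n+1,0)]$ with $1\le n<n_0$;

(b) $[\gamma(n,\pi-1),\gamma(n,\pi)]$ with $n\le n_0$ and $1\le\pi\le p_n$.
\smallskip

By \eqref{eq:next}, the non-gaps in the interior of an interval of type (a) are at distance $\lesssim\sqrt d$ from its right end. So it contains at most one long gap interval. The same holds for an interval of type (b), which has length $d$. By \eqref{eq:window}, only those with $\pi<\pi_n$ matter. Thus the number of long gap intervals is at most $n_0+\sum_{n\le n_0}\pi_n\lesssim d^{5/4}$. \qed

\end{document}
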